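\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Passive Inverse Scattering by a Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a time-dependent Lorentzian metric which is flat in the distant past is determined by the correlations, near one late instant, of a linear wave field that began as an unknown stationary noise. The past may also be curved, static and unknown, provided the metric is known outside a spatially bounded set.
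\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In a scattering experiment one prepares a wave, lets it cross a medium, and records what comes out. The inverse problem asks for the medium, given the outcome of all such experiments. When the medium is spacetime itself, the first step is seldom available. The waves that reach us were not prepared by anyone, we do not know what they were before they were scattered, and we record them during a negligible part of their history.

We ask whether such a record still determines a time-dependent Lorentzian metric. For metrics that do not depend on time, the boundary control method solves the problem with active sources \cite{BK}. It is also well understood that correlations of ambient noise can replace the sources in that case, see \cite{CdV,GP,HLOS}. These methods use long recordings of a medium that does not change. For time-dependent metrics, Kurylev, Lassas and Uhlmann \cite{KLU} recovered the conformal class in two ways: from the light of point sources filling the unknown region, and from the nonlinear interaction of waves sent by an observer. Hintz, S\'a Barreto, Uhlmann and Zhang \cite{HSUZ} carried the second idea over to scattering theory, and showed that the scattering operator of a semilinear wave equation determines the conformal class of a nontrapping metric; see also \cite{AILT}. Linearized passive problems from cosmology are studied in \cite{LOSU,VW}.

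Linear equations with time-dependent coefficients are harder, even with active sources. Uniqueness holds within a conformal class under curvature bounds \cite{AFO} and for separable wave speeds \cite{CJLT}, and it can fail on an infinite cylinder \cite{OS}. Oksanen, Rakesh and Salo \cite{ORS1,ORS2} proved it for two compactly supported perturbations of the Minkowski metric, one of which is small.

Here we use neither a nonlinearity nor any sources. The field is linear, and all we know of its initial state is that it was stationary and nondegenerate. The data are its correlations in an arbitrarily short time interval. We show that they determine the whole earlier spacetime.

To state the result, let $M=\R_t\times\R^n_y$ with $n\ge2$, and write $x=(t,y)$. For a smooth Lorentzian metric $g$ and a smooth real function $V$, consider
\begin{equation}\label{eq}
Pu:=-\square_gu+Vu=0 .
\end{equation}

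\begin{assumption}\label{as-g}
We assume the following.
\begin{itemize}
\item[(a)] The level sets of $t$ are spacelike, and for some constant $c_0>1$ the vector $\p_t+v\cdot\p_y$ is timelike when $|v|\le1/c_0$ and spacelike when $|v|\ge c_0$.
\item[(b)] For $t\ll0$ one has $g=-dt^2+h(y)$ and $V=V(y)\ge0$. We call this region the static past.
\end{itemize}
\end{assumption}

By (a), $g$ is globally hyperbolic. Let $E=E^+-E^-$ be the difference of the retarded and advanced inverses of $P$. A \emph{correlation function} is a real, symmetric, positive semidefinite distribution $\cC$ on $M\times M$ which solves \eqref{eq} in each variable. It may be the covariance $\mathbb E[\Phi(x)\Phi(x')]$ of a random solution $\Phi$, or the symmetrized two-point function of a quantum field.

\begin{assumption}\label{as-C}
In the static past, $\cC$ has the following properties.
\begin{itemize}
\item[(a)] It is stationary, that is, invariant under simultaneous translation of its two time variables.
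\item[(b)] There are $C>0$ and an integer $k\ge0$ such that, with $\Lambda=1-\p_t^2$,
\[
\Big|\int f'\,Ef\,d\mathrm{vol}_g\Big|^2\le C\,\cC(\Lambda^kf,\Lambda^kf)\,\cC(f',f')
\]
for all real test functions $f,f'$ supported there.
\end{itemize}
\end{assumption}

Condition (b) says that every mode is excited, with a power that decays at most polynomially in the frequency. For $k=0$ it is the uncertainty principle, so it holds for every quantum state whose two-point function is a distribution. It also holds, with $k=1$, for classical thermal noise when $\inf V>0$ or $n\ge3$. The noise need not be Gaussian, homogeneous or isotropic.

We say that $(g_1,V_1)$ and $(g_2,V_2)$ are \emph{equivalent} by a diffeomorphism $\Psi$ and a smooth function $\gamma$ if
\begin{equation}\label{equiv}
\Psi^*g_2=e^{2\gamma}g_1,\qquad \Psi^*P_2=e^{-\frac{n+3}2\gamma}\,P_1\,e^{\frac{n-1}2\gamma}.
\end{equation}
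This is the natural gauge of the problem. Our main result is that there is no other obstruction.

\begin{theorem}\label{main}
For $j=1,2$, let $(g_j,V_j)$ satisfy Assumption \ref{as-g}, and let $\cC_j$ be a correlation function for $P_j$ satisfying Assumption \ref{as-C}. Suppose that one of the following holds:
\begin{itemize}
\item[(I)] in the static past, $h_j$ and $V_j$ are constant for $j=1,2$;
\item[(II)] $(g_1,V_1)=(g_2,V_2)$ on $\R\times\{|y|>R_0\}$ for some $R_0$.
\end{itemize}
Let $\Sigma=\{T<t<T'\}$ be any time slab on which $(g_1,V_1)=(g_2,V_2)$. If
\[
\cC_1=\cC_2\quad\text{on }\Sigma\times\Sigma,
\]
then \eqref{equiv} holds on $\{t<T'\}$, for a diffeomorphism $\Psi$ of this set and a function $\gamma$ with $\Psi=\mathrm{id}$ and $\gamma=0$ on $\Sigma$. For the Klein--Gordon equation, $V_1=V_2\equiv m^2\ge0$, one has $\gamma=0$, and $\Psi$ is an isometry.
\end{theorem}

The two initial noises are not assumed to be equal, and neither are the two initial geometries. There is no smallness assumption and no condition on caustics. In case (I) the metrics need not decay, or approach each other, as $|y|\to\infty$. We do need the correlations on the whole slab, and we do not address stability.

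The information used in Theorem \ref{main} is not carried by singularities of the data. If a massive field starts in its vacuum, then $\cC_1-\cC_2$ is smooth on $\Sigma\times\Sigma$ whatever the two metrics were at earlier times \cite{FSW}. The theorem says that this smooth remainder retains the entire history of the spacetime.

A time-dependent metric creates particles in general \cite{Par}, although plane gravitational waves do not \cite{Gib}. Theorem \ref{main} shows that there are no exceptions of finite duration.

\begin{cor}\label{cor}
Let $V\equiv m^2\ge0$. Let $g$ satisfy Assumption \ref{as-g}(a), with $g=-dt^2+h_\pm$ for $\pm t\gg0$ and $h_\pm$ constant. Suppose that some state of the quantum field has a two-point distribution which is stationary both for $t\ll0$ and for $t\gg0$. Then $(M,g)$ is isometric to Minkowski space. In particular this holds if the vacuum evolves into the vacuum.
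\end{cor}

We prove Theorem \ref{main} by reducing it to the following statement about active measurements.

\begin{theorem}\label{active}
Let $g_1,g_2$ satisfy Assumption \ref{as-g}(a), and let $\Omega=\{t>T,\ |y|>R_0\}$. Suppose that $(g_1,V_1)=(g_2,V_2)$ on $\{t\le0\}\cup\Omega$. Suppose also that, for a fixed sign $\eps=\pm1$, smooth solutions of $P_ju_j=0$ which agree for $t\le0$ satisfy $u_2=\eps u_1$ in $\Omega$. Then \eqref{equiv} holds on $M$, with $\Psi=\mathrm{id}$ and $\gamma=0$ for $t\le0$.
\end{theorem}

The reduction is carried out in Section \ref{sec-noise}. From the unknown noise we first extract the vacuum, by a polar decomposition. This step adapts the purification of quasi-free states \cite{MV} and the idea behind Kay's uniqueness theorem \cite{Kay}. Evolving forward with $P_1$ and backward with $P_2$ then gives an operator of finite range which preserves positive frequencies. In case (I) we show that such an operator is a translation, up to a rescaling and a sign, because $(|\xi|^2+m^2)^{1/2}$ is branched in the complex domain. This branching also underlies the antilocality theorem of \cite{SG}, and a related conclusion for strictly local symmetries is in \cite{LW}. In case (II) we use the analyticity argument of Reeh and Schlieder \cite{RS}.

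Theorem \ref{active} is proved in Section \ref{sec-layer} by layer stripping, with points labelled by their earliest arrival times as in \cite{KLU,HSUZ}. The local step takes from \cite{ORS2} the use of eikonal coordinates and of a spanning family of null directions. It takes from \cite{KRS,ORS2} the use of delayed waves with an exponentially weighted estimate; see \cite{FO} for spherical waves. To allow caustics in both metrics, we work near one point at a time and follow only earliest arrivals. We also compare smooth solutions which vanish on a light cone, instead of solutions which jump across it.

\section{The forward problem and the correlation function}

We recall some standard facts, see \cite[Chapter 3]{BGP} and \cite[Chapter 23]{Hor}. Under Assumption \ref{as-g}(a), the level sets of $t$ are Cauchy surfaces. The operators $E^\pm$ are continuous from $C_c^\infty$ to $C^\infty$ and from $L^2_{\rm comp}$ to $H^1_{\rm loc}$, and $\supp E^\pm f\subset J^\pm(\supp f)$.

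Let $\cS$ be the space of real smooth solutions of \eqref{eq} with compactly supported Cauchy data. With $\nu$ the future unit normal, the symplectic form
\[
\sigma(u,v)=\int_{t=\rm const}(u\,\p_\nu v-v\,\p_\nu u)\,dS
\]
does not depend on the slice, and
\begin{equation}\label{green}
\sigma(u,Ef)=\int uf\,d\mathrm{vol}_g .
\end{equation}
The kernel of $E$ on $C_c^\infty$ is $PC_c^\infty$, and each $u\in\cS$ equals $Ef$ for some $f$ supported in any prescribed time slab. A correlation function therefore defines a bilinear form on $\cS$ by
\[
\mu(Ef,Ef')=\cC(f,f'),
\]
and this form is determined by the restriction of $\cC$ to any slab.

Now suppose that Assumption \ref{as-g}(b) holds for $t\le0$. We identify $\cS$ with $\cD=C_c^\infty(\R^n;\R^2)$ through the Cauchy data $(u_0,u_1)=(u,\p_tu)|_{t=0}$. Let $U_t$ be the evolution group of the static equation on $\cD$. Assumption \ref{as-C} says that $\mu$ is $U_t$-invariant and that
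\begin{equation}\label{nondeg}
|\sigma(u,v)|^2\le C\,\mu(\Lambda^ku,\Lambda^ku)\,\mu(v,v),\qquad u,v\in\cD .
\end{equation}

The metric $h$ is uniformly comparable to the Euclidean one. Hence $-\Delta_h+V$ is essentially self-adjoint on $C_c^\infty$ and has trivial kernel. Let $\omega$ be its square root. By Nash's bound, the kernel of $e^{-s\omega^2}$ is $O(s^{-n/2})$. As $n\ge2$, it follows that $C_c^\infty$ lies in the domain of $\omega^{-1/2}$. So we can define
\[
\iota:\cD\to L^2(\R^n,d\mathrm{vol}_h;\C),\qquad \iota u=\omega^{1/2}u_0-i\omega^{-1/2}u_1 .
\]
Its range is dense, since $\omega^{1/2}C_c^\infty$ and $\omega^{3/2}C_c^\infty\subset\omega^{-1/2}C_c^\infty$ are dense. Moreover
\begin{equation}\label{iota}
\iota U_t=e^{it\omega}\iota,\qquad \im\langle\iota u,\iota v\rangle=\sigma(u,v).
\end{equation}
The form $\frac12\re\langle\iota u,\iota v\rangle$ is the covariance of the vacuum.

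\section{Preliminaries}

In this section $g$ satisfies Assumption \ref{as-g}(a).

\subsection{Lorentzian manifolds and arrival times}
We use the following facts from \cite[Chapters 10 and 14]{ON}. The causal relation is closed and the chronological relation is open. A causal curve whose endpoints are not chronologically related is a null geodesic, up to parametrization, and none of its interior points is conjugate to its initial point.

For $x\in M$ and $a\in\R^n$, define the \emph{arrival time}
\[
\varphi(x,a)=\min\{s:(s,a)\in J^+(x)\}.
\]
The lines $y=a$ are timelike. So the facts above show that $\varphi$ is continuous and that $\{\varphi(\cdot,a)\le s\}=J^-((s,a))$. In particular, $\varphi(\cdot,a)$ is nondecreasing along future directed causal curves. Also
\begin{equation}\label{bounds}
t+c_0^{-1}|a-y|\le\varphi(x,a)\le t+c_0|a-y| .
\end{equation}
For $a\ne y$, a causal curve from $x$ to $(\varphi(x,a),a)$ will be called \emph{optimal}. Its endpoint is not in the open set $I^+(x)$, so it is a null geodesic.

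We say that $a\neq y$ is \emph{regular} for $x$ if there is an optimal curve $\Gamma$ with the following two properties.
\begin{itemize}
\item For each $z\in\Gamma$ other than the final point, $\varphi$ is smooth near $(z,a)$. Its gradient in the first variable is null and nonzero there, and is tangent to $\Gamma$ at $(z,a)$.
\item The direction of $d_x\varphi(x,a')$, as a function of $a'$ near $a$, is an open map into the null directions at $x$.
\end{itemize}

\begin{lemma}\label{arrival}
\begin{itemize}
\item[(1)] For every $x$, the regular points are dense in $\R^n$.
\item[(2)] If $\varphi(x,\cdot)=\varphi(x',\cdot)$ on a nonempty open set, then $x=x'$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Take any optimal curve $\Gamma$ from $x$, and an interior point $p=(s,a)$ of $\Gamma$ close to its end. It suffices to show that $a$ is regular.

Let $z\in\Gamma$ precede $p$. Consider a causal curve from $z$ to a point $(s',a)$ with $s'\le s$, and continue it vertically to $p$ and then along $\Gamma$. The result must be a null geodesic. Hence $\varphi(z,a)=s$, and the segment of $\Gamma$ from $z$ to $p$ is the only optimal curve. Its endpoints are not conjugate.

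For $(z',p')$ near $(z,p)$ there is therefore a smooth branch $v$ of $\exp_{z'}^{-1}p'$ which continues this segment. Put $\Xi(z',p')=g(v,v)$. By uniqueness and the continuity of $\varphi$, the optimal geodesics for $(z',a')$ near $(z,a)$ belong to this branch. Thus $\varphi$ solves $\Xi(z',(\varphi,a'))=0$. By the Gauss lemma, the gradients of $\Xi$ in its two variables are nonzero and tangent to the geodesic. Since $\p_t$ is timelike, the implicit function theorem applies and gives the first property. Finally, near $p$ the light cone of $x$ is a graph over the variable $a'$, so $a'\mapsto\exp_x^{-1}(\varphi(x,a'),a')$ is a local diffeomorphism into the null cone. This gives the second property.

(2) We may assume $t(x)\le t(x')$, and that the open set contains neither $y(x)$ nor $y(x')$. Let $\Gamma$ be an optimal curve from $x$ which ends over this set, and take $p$ as above. There is a causal curve from $x'$ to $p$. Continued along $\Gamma$, it is optimal for $x'$, and so it is a geodesic. Hence $x'$ lies on $\Gamma$, before its end.

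By (1), there are two such curves $\Gamma$ with different initial directions. If $x'\ne x$, then following one of them up to $x'$ and the other afterwards gives an optimal curve with a corner. This is impossible.
\end{proof}

\subsection{Smooth waves vanishing on a light cone}

\begin{lemma}\label{waves}
Let $a_0$ be regular for $x_0$, let $s_0=\varphi(x_0,a_0)$, and let $N$ be a neighborhood of the point $(s_0,a_0)\in M$. There is a family of solutions $u(x;s,a)$ of \eqref{eq} on $M$, defined for $(s,a)$ near $(s_0,a_0)$ and smooth in all variables, with the following properties on a fixed neighborhood of $x_0$.
\begin{itemize}
\item[(1)] One has $u=0$ and $\p_su\ne0$ where $s=\varphi(x,a)$.
\item[(2)] One has $u\,1_{\{\varphi(\cdot,a)<s\}}=Ef$, for some $f\in L^2_{\rm comp}$ supported in $N\cap J^-((s,a))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the optimal curve, extended slightly to the past. We work in a slab $t_1\le t\le t_2$, with $t_1$ slightly less than $t(x_0)$ and $t_2$ slightly less than $s_0$. In this slab $\varphi$ is smooth near $\Gamma\times\{a_0\}$.

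The series $\sum_{j\ge1}(s-\varphi)^jb_j(x,a)$ is a formal solution of \eqref{eq} if
\[
j\,(2\nabla\varphi+\square_g\varphi)\,b_j=-Pb_{j-1},\qquad b_0=0 .
\]
We solve these transport equations with data on $t=t(x_0)$ supported near $x_0$, and with $b_1(x_0,a)=1$. The $b_j$ are then supported in a thin tube around $\Gamma$. Let $u'$ be a Borel sum of the series, supported in this tube. Then $r=Pu'$ vanishes to infinite order on $\{\varphi=s\}$, so both functions $r_\pm=r\,1_{\{\pm(\varphi-s)>0\}}$ are smooth.

Solve $Pu_+=r_+$ with zero data at $t_1$, and $Pu_-=r_-$ with zero data at $t_2$. Since $\varphi$ is monotone along causal curves, $u_\pm$ is supported in $\{\pm(\varphi-s)\ge0\}$. Hence $u=u'-u_+-u_-$ is a solution satisfying (1). We extend it to $M$ by solving the Cauchy problem.

The hypersurface $\{\varphi=s\}$ is characteristic and $u'$ vanishes on it, so $P(u'1_{\{\varphi<s\}})=r_-$. Thus
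\[
v=u\,1_{\{\varphi<s\}}=u'\,1_{\{\varphi<s\}}-u_-
\]
is an $H^1$ solution in the slab, supported in $J^-((s,a))$. Let $\chi(t)$ fall from $1$ to $0$ just before $t_2$, and put $f=-P(\chi v)$. Near $x_0$ we have $E^+f=0$ and $E^-f=-v$. Finally, $\supp f\subset N$ if $t_2$ is close enough to $s_0$ and $(s,a)$ is close enough to $(s_0,a_0)$.
\end{proof}

\section{Reconstruction of scattering data from correlations}\label{sec-noise}

In this section we deduce Theorem \ref{main} from Theorem \ref{active}. After a shift of time, both spacetimes are static for $t\le0$, and $T>0$. We replace $(g_2,V_2)$ by $(g_1,V_1)$ for $t\ge T'$, so that they agree for all $t\ge T$.

Let $R:\cD\to\cD$ evolve Cauchy data from $t=0$ to $t=T$ with $P_1$, and then back to $t=0$ with $P_2$. Both $R$ and $R^{-1}$ are continuous, and they enlarge supports by at most $2c_0T$. Since $\cC_1=\cC_2$ on $\Sigma\times\Sigma$,
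\begin{equation}\label{Rpres}
\sigma_2(Ru,Rv)=\sigma_1(u,v),\qquad \mu_2(Ru,Rv)=\mu_1(u,v).
\end{equation}

\subsection{Recovering the vacuum}

\begin{prop}\label{vacuum}
There is a unitary, complex linear operator $\cU$ such that $\cU\iota_1=\iota_2R$.
\end{prop}

\begin{proof}
We drop the index $j$, and show that $\|\iota u\|$ can be computed from the two forms $\sigma$ and $\mu$ alone.

By \eqref{nondeg}, $\mu$ is positive definite. Let $\mathcal K$ be the completion of the complexification $\cD_\C$ for the inner product $\langle u,v\rangle_\mu=\mu(u,\bar v)$. The group $U_t$ extends to a unitary group $e^{itL}$ on $\mathcal K$. Since $\cC$ is a distribution, this group is strongly continuous, $iL=\p_t$ on $\cD_\C$, and $\Lambda=1+L^2$. The dense subspace $\cD_\C$ is invariant under $L$ and $e^{itL}$, so it is a core for every power of $L$ \cite[Lemma 2.1]{Che}. In particular $\Lambda^k\cD_\C$ is dense.

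By \eqref{nondeg}, there is a symmetric operator $A:\cD_\C\to\mathcal K$ with
\[
\langle Au,v\rangle_\mu=i\sigma(u,\bar v),
\]
and $A=B\Lambda^k$ with $B$ bounded. Both forms are $U_t$-invariant, so $B$ commutes with $e^{itL}$. As $A$ is symmetric, $B$ is self-adjoint. Hence $A$ is essentially self-adjoint on $\cD_\C$, and its closure is the product of the commuting self-adjoint operators $B$ and $\Lambda^k$. Consequently $|A|$ is determined by $\sigma$ and $\mu$.

For $u\in\cD_\C$, consider the signed measure $\nu_u(I)=\langle1_I(L)Au,u\rangle_\mu$ on $\R$. With $v_\pm=\omega^{1/2}u_0\mp i\omega^{-1/2}u_1$, a direct computation gives
\[
\int e^{it\lambda}\,d\nu_u(\lambda)=i\sigma(U_tu,\bar u)
=\tfrac12\langle e^{it\omega}v_+,v_+\rangle-\tfrac12\langle e^{-it\omega}v_-,v_-\rangle .
\]
Recall that $\omega\ge0$ has trivial kernel. So $\nu_u$ is nonnegative on $(0,\infty)$, is nonpositive on $(-\infty,0)$, and has no atom at $0$. Since $\cD_\C$ is a core for $A$, it follows that $|A|=A\sgn L$. For real $u$ we obtain
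\[
\langle|A|u,u\rangle_\mu=\tfrac12\|v_+\|^2+\tfrac12\|v_-\|^2=\|\iota u\|^2 .
\]

Now \eqref{Rpres} gives $\|\iota_2Ru\|=\|\iota_1u\|$. Together with \eqref{iota}, this shows that $\iota_1u\mapsto\iota_2Ru$ preserves the complex inner product. This map has dense domain and dense range, so it extends to a complex linear unitary operator.
\end{proof}

\subsection{A flat past}

\begin{prop}\label{rigid}
In case (I) there are $\lambda>0$, $(t_0,y_0)\in\R^{1+n}$ and $\eps=\pm1$ with the following properties. One has $\omega_2=\lambda\omega_1$, and solutions of $P_ju^{(j)}=0$ which agree for $t\ge T$ satisfy
\begin{equation}\label{transl}
u^{(2)}(t,y)=\eps\,\lambda^{\frac{n-1}2}\,u^{(1)}(\lambda t+t_0,\,y+y_0)\qquad\text{for }t\ll0 .
\end{equation}
\end{prop}

\begin{proof}
Here $\omega_j$ is the Fourier multiplier $Q_j(\xi)^{1/2}$, where $Q_j(\xi)=h_j^{-1}(\xi,\xi)+V_j$. As $n\ge2$, the polynomial $Q_j$ has no repeated factor.

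Write $R=(R_{pq})_{p,q=0,1}$. By Proposition \ref{vacuum}, $R$ extends to an isometry between the completions of $\cD$ for the norms $\|\iota_j\cdot\|$. Under $\iota$, multiplication by $i$ corresponds to $(u_0,u_1)\mapsto(\omega^{-1}u_1,-\omega u_0)$. The complex linearity of $\cU$ therefore gives
\begin{equation}\label{intertw}
\omega_2R_{00}=R_{11}\omega_1,\qquad \omega_2R_{01}\omega_1=-R_{10}.
\end{equation}

\smallskip
\noindent\emph{Step 1: $R$ commutes with spatial translations.}
Fix real $f,f'\in C_c^\infty(\R^n)$, write $f_z=f(\cdot-z)$, and set
\[
K_{pq}(y,z)=\int f'_{z+y}\,R_{pq}f_z,\qquad
k_{pq}(\xi,z)=\int e^{-iy\cdot\xi}K_{pq}(y,z)\,dy .
\]
The norms $\|\iota_j\cdot\|$ are translation invariant, so $K_{pq}$ is bounded. It vanishes for $|y|$ larger than a constant. Hence $k_{pq}$ is an entire function of $\xi$ with values in $L^\infty(\R^n_z)$. Let $\hat k_{pq}(\xi,\theta)$ be its Fourier transform in $z$, which is a distribution in $\theta$.

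Pair \eqref{intertw} with $\alpha*f'$ and $\beta*f$, where $\hat\alpha,\hat\beta\in C_c^\infty(\R^n\setminus0)$. This gives, for real $\xi\ne0$ and $\theta\ne\xi$,
\begin{equation}\label{symb}
\omega_2(\xi)\,\hat k_{00}=\omega_1(\xi-\theta)\,\hat k_{11},\qquad
\omega_2(\xi)\,\omega_1(\xi-\theta)\,\hat k_{01}=-\hat k_{10}.
\end{equation}

Let $\theta_0\in\R^n$ be such that $Q_1(\cdot-\theta_0)$ is not a constant multiple of $Q_2$. This holds for every $\theta_0\ne0$, because $Q_2$ has no linear term. Then $Q_2$ has a simple zero $\xi_*\in\C^n$ with $Q_1(\xi_*-\theta_0)\ne0$. Join $\xi_*$ to a real point $\xi_0\notin\{0,\theta_0\}$ by an embedded arc on which $Q_1(\cdot-\theta_0)\ne0$. Let $Z\subset\C^n$ be a thin simply connected neighborhood of this arc. For $\theta$ near $\theta_0$, the function $\omega_1(\xi-\theta)$ continues from $\xi_0$ to a nonvanishing holomorphic function on $Z$, smooth in $\theta$.

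For a test function $\chi$ supported near $\theta_0$, the functions
\[
H_0(\xi)=\langle\hat k_{00}(\xi,\cdot),\chi\rangle,\qquad
H_1(\xi)=\langle\hat k_{11}(\xi,\cdot),\omega_1(\xi-\cdot)\chi\rangle
\]
are holomorphic on $Z$. By \eqref{symb}, $Q_2H_0^2=H_1^2$ at real points near $\xi_0$, and hence on $Z$. Unless both sides vanish identically, the left side has odd order along $\{Q_2=0\}$ at $\xi_*$, while the right side has even order. So $H_0=H_1=0$. Thus $\hat k_{00}$ and $\hat k_{11}$ vanish near $\theta_0$, first for $\xi\in Z$ and then for all $\xi$. The second identity in \eqref{symb} gives the same for $\hat k_{01}$ and $\hat k_{10}$.

If $Q_1$ and $Q_2$ were not proportional, this would apply to all $\theta_0$ and all $f,f'$, and give $R=0$. Hence $\omega_2=\lambda\omega_1$ for some $\lambda>0$. Moreover, $k_{pq}(\xi,\cdot)$ is a bounded function whose Fourier transform is supported at $0$, so it is constant. Thus $K_{pq}$ does not depend on $z$, and $R$ commutes with translations.

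\smallskip
\noindent\emph{Step 2: the symbol of $R$.}
The operators $R$ and $R^{-1}$ are now convolutions with compactly supported distributions. So the symbol $\hat R(\xi)$ is entire, of exponential type, and invertible at every $\xi\in\C^n$. By \eqref{intertw} it has the form
\[
\hat R=\begin{pmatrix}\alpha&\beta\\-\lambda Q_1\beta&\lambda\alpha\end{pmatrix}.
\]
On the complex mass shell $X=\{(\tau,\xi)\in\C^{1+n}:\tau^2=Q_1(\xi)\}$ we get
\begin{equation}\label{eigen}
\hat R(\xi)\binom1{i\tau}=F(\tau,\xi)\binom1{i\lambda\tau},\qquad F=\alpha+i\tau\beta .
\end{equation}
In particular $F$ has no zeros on $X$.

The space $X$ is simply connected: it is a cone if $V_1=0$, and it retracts onto $S^n$ otherwise. So $F$ has a continuous logarithm, holomorphic at the smooth points of $X$. Splitting it into its even and odd parts in $\tau$, write
\[
\log F=\ell_0(\xi)+\tau\ell_1(\xi).
\]
The functions $\ell_0,\ell_1$ are holomorphic where $Q_1\ne0$. They extend across the simple zeros of $Q_1$, where $\tau$ is one of a system of local coordinates on $X$. They extend across $\xi=0$ by Hartogs' theorem. So they are entire.

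We have $\re(\ell_0\pm\tau\ell_1)\le C(1+|\xi|)$. Adding the two inequalities shows that $\ell_0$ is affine, and then $|\re(\tau\ell_1)|\le C(1+|\xi|)$. Restrict to a line $\xi=\zeta\eta$, with $\eta\in\R^n\setminus0$ and $\zeta\in\C$. For large $|\zeta|$, each branch of $\tau$ is single valued and comparable to $\zeta$. The Laurent expansion then gives $\tau\ell_1=O(|\zeta|)$. So $\ell_1$ is constant on each such line, and hence constant.

Thus $\log F$ is an affine function of $(\tau,\xi)$. Since $R$ is an isometry and $h_2=\lambda^{-2}h_1$, we have $|F|=\lambda^{(n-1)/2}$ at the real points of $X$. These points do not lie in a hyperplane. Since $R$ is real, $F(-\tau,-\xi)=\overline{F(\tau,\xi)}$ there. Hence
\[
F=\eps\,\lambda^{\frac{n-1}2}e^{i(t_0\tau+y_0\cdot\xi)}
\]
with $t_0,y_0$ real and $\eps=\pm1$. Now \eqref{eigen} gives \eqref{transl} for compactly supported Cauchy data. The general case follows by finite speed of propagation.
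\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Case (I).} Choose a diffeomorphism $\Theta(t,y)=(\alpha(t),y+\beta(t))$ and a function $\gamma_0(t)$ such that
\begin{align*}
\Theta&=\mathrm{id}, & \gamma_0&=0 &&\text{for }t\ge0,\\
\Theta(t,y)&=(\lambda t+t_0,y+y_0), & \gamma_0&=-\log\lambda &&\text{for }t\ll0 .
\end{align*}
We can keep $\alpha'$ between fixed positive constants and make $|\beta'|$ as small as we wish. Then $e^{2\gamma_0}\Theta^*g_1$ satisfies Assumption \ref{as-g}(a). Replace $(g_1,V_1)$ by the equivalent pair with this metric, whose solutions are $e^{-(n-1)\gamma_0/2}u^{(1)}\circ\Theta$. For $t\ll0$ the new pair equals $(g_2,V_2)$, because $\omega_2=\lambda\omega_1$. By \eqref{transl}, solutions which agree for $t\ge T$ now agree up to the factor $\eps$ for $t\ll0$. Theorem \ref{active}, with $t$ replaced by $T-t$, gives \eqref{equiv}.

\emph{Case (II).} Let $R_1=R_0+c_0T+1$, and let $v\in\cD$ be supported in $\{|y|>R_1\}$. By finite speed of propagation, $R$ is the identity on such data, and $U^{(1)}_tv=U^{(2)}_tv$ for small $|t|$. Hence
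\[
\cU e^{it\omega_1}\iota_1v=e^{it\omega_2}\iota_2v
\]
for small $|t|$. Since $\cU$ is complex linear, both sides are holomorphic in $\im t>0$ and continuous up to the real axis. So the identity holds for all real $t$. By \eqref{iota}, for every $u\in\cD$,
\[
\sigma_2(v,U^{(2)}_{-t}Ru)=\im\langle e^{it\omega_2}\iota_2v,\cU\iota_1u\rangle
=\im\langle e^{it\omega_1}\iota_1v,\iota_1u\rangle=\sigma_1(v,U^{(1)}_{-t}u).
\]
Thus solutions which agree for $t\ge T$ also agree in $\{t<0,\ |y|>R_1\}$. Again Theorem \ref{active}, with time reversed, gives \eqref{equiv}.

Finally, let $V_1=V_2\equiv m^2$. Applying \eqref{equiv} to the constant function $1$, we see that $w=e^{(n-1)\gamma/2}$ solves
\[
-\square_{g_1}w+m^2w=m^2w^{\frac{n+3}{n-1}} .
\]
The constant $1$ solves the same equation, and $w=1$ for $t\ge T$. By uniqueness in the Cauchy problem, $w=1$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
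Let $g_1=g$, and let $g_2=-dt^2+h_+$ on all of $M$. Let $\cC_1$ be the correlation function of the state, and let $\cC_2$ be the correlation function for $g_2$ which equals $\cC_1$ at late times. Both satisfy Assumption \ref{as-C} with $k=0$, so case (I) of Theorem \ref{main} applies.
\end{proof}

\section{A layer stripping method}\label{sec-layer}

It remains to prove Theorem \ref{active}.

\subsection{Local uniqueness}
Let $L$ and $\tilde L$ be real operators near a point $x_0$, both of the form $A^{pq}\p_p\p_q+B^p\p_p$, with smooth coefficients, Lorentzian principal part and $A^{00}=1$. Let $\psi$ be a smooth function such that $\psi(x_0)=0$ and $d\psi(x_0)$ is timelike for $\tilde L$.

For $a$ in a finite set $\cA$, let $\varphi_a$ and $\tilde\varphi_a$ be smooth solutions of the eikonal equations of $L$ and $\tilde L$. Let $z_a(x,s)$ and $\tilde z_a(x,s)$ be smooth functions with $Lz_a=\tilde L\tilde z_a=0$. Here $s$ ranges over a compact interval $I$, whose interior contains the numbers $\varphi_a(x_0)$.

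\begin{prop}\label{local}
Assume the following.
\begin{itemize}
\item[(1)] On $\{\psi<0\}$ one has $L=\tilde L$, $\varphi_a=\tilde\varphi_a$ and $z_a=\tilde z_a$.
\item[(2)] One has $z_a(x,\varphi_a(x))=\tilde z_a(x,\tilde\varphi_a(x))=0$ and $\p_sz_a(x_0,\varphi_a(x_0))\ne0$.
\item[(3)] A quadratic form $F^{pq}\xi_p\xi_q$ with $F^{00}=0$ which vanishes at all the $d\varphi_a(x_0)$ is zero.
\item[(4)] There are $a^0,\dots,a^n\in\cA$ such that $\varphi_{a^p}=\tilde\varphi_{a^p}$ and the $d\varphi_{a^p}(x_0)$ are linearly independent.
\end{itemize}
Then $L=\tilde L$ near $x_0$.
\end{prop}

\begin{proof}
We work on a small ball $B_{2\delta}$ centered at $x_0$. Put $w_a=\tilde z_a-z_a$ and
\[
W(x)=\sum_{a\in\cA}\ \sum_{|\alpha|\le1,\ j\le2}\ \sup_{s\in I}|\p_x^\alpha\p_s^jw_a(x,s)| .
\]
We first prove the pointwise bound
\begin{equation}\label{pointwise}
|\tilde A-A|+|\tilde B-B|\le CW .
\end{equation}

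Fix $a$ and omit it from the notation. Let
\[
c=\tilde\varphi-\varphi,\qquad e(x)=\p_sz(x,\varphi(x)),\qquad \tilde e(x)=\p_s\tilde z(x,\tilde\varphi(x)).
\]
By (2),
\[
w(x,\varphi)=\tilde z(x,\varphi)-\tilde z(x,\tilde\varphi)=-c\,b_1,\qquad
\tilde e-e=(\p_sw)(x,\varphi)+c\,b_2,
\]
with smooth functions $b_1,b_2$. By (1), $b_1(x_0)=e(x_0)\ne0$. Therefore
\begin{equation}\label{ce}
|c|+|dc|+|\tilde e-e|+|d(\tilde e-e)|\le CW .
\end{equation}
The two eikonal equations give $(\tilde A-A)(d\varphi,d\varphi)=O(|dc|)$. By (3), which persists near $x_0$, we get $|\tilde A-A|\le CW$.

Next write $z=(s-\varphi)b(x,s)$, and evaluate $Lz=0$ at $s=\varphi(x)$. Using the eikonal equation, and doing the same for $\tilde z$, we find
\[
e\,L\varphi+2A(d\varphi,de)=0,\qquad \tilde e\,\tilde L\tilde\varphi+2\tilde A(d\tilde\varphi,d\tilde e)=0 .
\]
Subtract these for $a=a^p$, where $\tilde\varphi=\varphi$. By \eqref{ce} and the bound on $\tilde A-A$, we get $(\tilde B-B)\cdot d\varphi_{a^p}=O(W)$. With (4), this proves \eqref{pointwise}.

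Now let $\psi_1=\psi+|x-x_0|^2$, and write $\|f\|_\kappa=\|e^{-\kappa\psi_1}f\|_{L^2(B_{2\delta})}$. For small $\delta$, the covector $d\psi_1$ is timelike on the closed ball. The standard energy inequality then gives
\[
\kappa\,(\|f\|_\kappa+\|df\|_\kappa)\le C\|\tilde Lf\|_\kappa,\qquad f\in C_c^\infty(B_{2\delta}),\quad\kappa\gg1 .
\]
Apply it to $\chi\,\p_s^jw_a$ with $j\le3$, where $\chi$ is a cutoff equal to $1$ on $B_\delta$. By (1), $\psi_1\ge\delta^2$ on the part of $\supp w_a$ outside $B_\delta$. By \eqref{pointwise},
\[
\tilde L\,\p_s^jw_a=(L-\tilde L)\,\p_s^jz_a=O(W).
\]
Hence, uniformly for $s\in I$,
\[
\sum_{|\alpha|\le1,\ j\le3}\|\p_x^\alpha\p_s^jw_a(\cdot,s)\|_\kappa\le C\kappa^{-1}\|W\|_\kappa+Ce^{-\kappa\delta^2}.
\]
Since $\sup_I|f|\le C\int_I(|f|+|\p_sf|)\,ds$, the right side also bounds $\|W\|_\kappa$. So $\|W\|_\kappa\le Ce^{-\kappa\delta^2}$ for all large $\kappa$. This forces $W=0$ where $\psi_1<\delta^2$, and \eqref{pointwise} completes the proof.
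\end{proof}

\subsection{Matching the points of the two spacetimes}
From now on we assume the hypotheses of Theorem \ref{active}. Let $\cT$ map a solution of $P_1u=0$ to the solution of $P_2u=0$ which equals it for $t\le0$. This map is a continuous bijection, on smooth solutions and on distribution solutions, and it preserves the symplectic forms. By \eqref{green}, the hypothesis $\cT u=\eps u$ in $\Omega$ gives
\begin{equation}\label{TE}
\cT E_1f=\eps E_2f,\qquad f\in L^2_{\rm comp}(\Omega),
\end{equation}
first for smooth $f$ and then by continuity.

Let $\varphi_j$ be the arrival times of $g_j$. By \eqref{bounds}, there is a continuous function $\rho(x)>|y|$ such that $(\varphi_j(x,a),a)\in\Omega$ whenever $|a|>\rho(x)$. We write $x\sim\tilde x$ if
\begin{equation}\label{sim}
\varphi_2(\tilde x,a)\le\varphi_1(x,a)\ \text{ for }|a|>\rho(x),\qquad
\varphi_1(x,a)\le\varphi_2(\tilde x,a)\ \text{ for }|a|>\rho(\tilde x).
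\end{equation}
This relation is closed. By Lemma \ref{arrival}(2), each of $x$ and $\tilde x$ determines the other.

Let $O$ be the open set of points near which there are a diffeomorphism $\Psi$ onto an open subset of $M$, and a smooth nonvanishing function $G$, such that
\begin{equation}\label{localT}
(\cT u)\circ\Psi=Gu\qquad\text{for all smooth solutions of }P_1u=0 .
\end{equation}
By approximation, \eqref{localT} then also holds for $u=E_1f$ with $f\in L^2_{\rm comp}$.

\begin{lemma}\label{match}
If \eqref{localT} holds near $x$, then $x\sim\Psi(x)$.
\end{lemma}

\begin{proof}
For $|a|>\rho(x)$, put $p_a=(\varphi_1(x,a),a)\in\Omega$. If $a$ is regular for $x$, Lemma \ref{waves} gives sources $f$, supported arbitrarily close to $p_a$, with $x\in\supp E_1f$. By \eqref{TE} and \eqref{localT}, $\Psi(x)\in\supp E_2f$. Hence
\[
\Psi(x)\in J_2^-(p_a)\qquad\text{or}\qquad\Psi(x)\in J_2^+(p_a).
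\]
By density, this holds for all $|a|>\rho(x)$.

The two alternatives define relatively closed subsets of $\{|a|>\rho(x)\}$ with at most one common point. As $n\ge2$, this region stays connected when a point is removed. The second alternative fails for large $|a|$, so the first holds throughout. This is the first inequality in \eqref{sim}. The second follows by exchanging the two spacetimes.
\end{proof}

It follows that $\Psi$ and $G$ are well defined on $O$, and that $\Psi$ is injective. Clearly $\{t<0\}\subset O$, with $\Psi=\mathrm{id}$ and $G=1$ there. By injectivity, $\Psi$ maps $O\cap\{t\ge0\}$ into $\{t\ge0\}$. Then \eqref{bounds} and \eqref{sim} show that $\Psi$ maps bounded sets to bounded sets.

\subsection{Layer stripping steps}
We claim that $O=M$. Suppose not. The function $t+(2c_0)^{-1}(1+|y|^2)^{1/2}$ has timelike differential for $g_1$, and it is proper on $\{t\ge0\}$. So it attains its minimum over $M\setminus O$ at some point $x_0$. Let $\psi$ be this function minus its minimum. Then
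\[
D=\{\psi<0\}\subset O .
\]
We will show that $x_0\in O$.

\subsubsection*{Step 1: the gauge}
As $x\to x_0$ in $D$, the points $\Psi(x)$ stay bounded. By the properties of $\sim$, they converge to the unique point $\tilde x_0$ with $x_0\sim\tilde x_0$.

We apply Lemma \ref{arrival}(1) twice. First choose a point which is regular for $\tilde x_0$ and $g_2$, with norm larger than $\rho(x_0)$ and $\rho(\tilde x_0)$. Then choose $a_0$ close to it which is regular for $x_0$ and $g_1$. By Lemma \ref{match},
\begin{equation}\label{phieq}
\varphi_2(\Psi(x),a)=\varphi_1(x,a)\qquad\text{for $x\in D$ near $x_0$ and $a$ near $a_0$.}
\end{equation}
Put $s_0=\varphi_1(x_0,a_0)=\varphi_2(\tilde x_0,a_0)$. Let $u(x;s,a)$ be the solutions for $P_1$ given by Lemma \ref{waves}, for a small neighborhood $N\subset\Omega$ of $(s_0,a_0)$. Fix a compact interval $I$ around $s_0$ and a small ball of parameters $a$ around $a_0$ on which they are defined, with $\varphi_1(x_0,a)$ in the interior of $I$. All points $a$ below are taken from this ball.

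For each $j$, the directions of $d_x\varphi_j$ fill an open piece of the null cone as $a$ ranges over any small open set. Such a piece lies in no hyperplane. So we can choose $a^0,\dots,a^n$ such that the functions $\varphi_1(\cdot,a^p)$ are coordinates near $x_0$, and the functions $\varphi_2(\cdot,a^p)$ are coordinates near $\tilde x_0$. Define a local diffeomorphism $\Psi_0$ by
\[
\varphi_2(\Psi_0(x),a^p)=\varphi_1(x,a^p),\qquad p=0,\dots,n .
\]
By \eqref{phieq}, $\Psi_0=\Psi$ in $D$ near $x_0$.

Next choose a real smooth solution $u_*$ of $P_1u_*=0$ with $u_*(x_0)\ne0$ and $(\cT u_*)(\tilde x_0)\ne0$. To a solution $u$ we associate, near $x_0$, the functions
\begin{equation}\label{zz}
z=\frac u{u_*},\qquad \tilde z=\frac{\cT u}{\cT u_*}\circ\Psi_0 .
\end{equation}
They solve wave equations $Lz=0$ and $\tilde L\tilde z=0$ without terms of order zero, and $z=\tilde z$ in $D$ by \eqref{localT}.

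Normalize $L$ by $A^{00}=1$. The operator $\tilde L-\tilde A^{00}L$ has no $\p_t^2$ term, and in $D$ it annihilates every $z$. Since the Cauchy data of $z$ are arbitrary, it vanishes in $D$. In particular $\tilde A^{00}(x_0)\ne0$. After normalizing $\tilde L$ as well, we have $L=\tilde L$ in $D$.

Thus $g_1$ and $\Psi_0^*g_2$ have the same null cone at $x_0$. Their time orientations agree, since the arrival times increase toward the future in both. So $\psi$ is a time function for $\Psi_0^*g_2$ near $x_0$.

\subsubsection*{Step 2: the transferred waves vanish on the light cones of $g_2$}
Let $u=u(\cdot;s,a)$. We claim that, on a neighborhood of $\tilde x_0$ independent of $(s,a)$,
\begin{equation}\label{vanish}
\cT u=0\quad\text{on }\{\varphi_2(\cdot,a)=s\}.
\end{equation}

Let $v=E_1f$ be as in Lemma \ref{waves}(2). The metrics agree near $(s_0,a_0)$, so $\supp f\subset J_2^-((s,a))$ if $N$ is small. Also $\tilde x_0$ is earlier than $N$, so $E_2^+f=0$ near $\tilde x_0$. By \eqref{TE}, near $\tilde x_0$,
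\[
\cT v=0\quad\text{on }\{\varphi_2(\cdot,a)>s\}.
\]

On the other hand, $u-v$ vanishes on $\{\varphi_1(\cdot,a)<s\}$ near $x_0$. By \eqref{localT} and \eqref{phieq}, the solution $\cT(u-v)$ vanishes on $\Psi_0(D)\cap\{\varphi_2(\cdot,a)<s\}$ near $\tilde x_0$. Fix a time $t_1$ slightly less than $t(\tilde x_0)$. Since $\psi$ is a time function for $\Psi_0^*g_2$, the set $J_2^-(\tilde x)\cap\{t=t_1\}$ lies in $\Psi_0(D)$ for all $\tilde x$ close to $\tilde x_0$. If $\varphi_2(\tilde x,a)<s$, this set also lies in $\{\varphi_2(\cdot,a)<s\}$. By finite speed of propagation, $\cT(u-v)$ then vanishes near $\tilde x$.

Combining the two sides, we get
\[
\cT v=(\cT u)\,1_{\{\varphi_2(\cdot,a)<s\}}\quad\text{near }\tilde x_0 .
\]
Here $\cT u$ is smooth, while $\cT v\in H^1_{\rm loc}$ by \eqref{TE}. So there is no jump, and \eqref{vanish} follows.

\subsubsection*{Step 3: crossing the point $x_0$}
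Put $\varphi_a=\varphi_1(\cdot,a)$ and $\tilde\varphi_a=\varphi_2(\Psi_0(\cdot),a)$. Let $z_a,\tilde z_a$ correspond to $u(\cdot;s,a)$ by \eqref{zz}.

As $n\ge2$, a quadratic form which vanishes on an open piece of the null cone is a multiple of the dual metric. So we can enlarge $\{a^0,\dots,a^n\}$ to a finite set $\cA$ satisfying condition (3) of Proposition \ref{local}. Conditions (1) and (4) hold by Step 1. Condition (2) holds by Lemma \ref{waves} and Step 2. Hence $L=\tilde L$ near $x_0$.

For every solution $u$, the two functions in \eqref{zz} now solve the same equation near $x_0$, and they agree where $\psi<0$. So they agree on a neighborhood of $x_0$ which does not depend on $u$. This is \eqref{localT}, with $\Psi=\Psi_0$ and $G=((\cT u_*)\circ\Psi_0)/u_*$. Thus $x_0\in O$, a contradiction.

\subsection{Proof of Theorem \ref{active}}
We have shown that $O=M$. So $\Psi$ is an injective local diffeomorphism of $M$, with $x\sim\Psi(x)$. Exchanging the two spacetimes shows that every $\tilde x$ is related to some $x$. Hence $\Psi$ is onto. The function $G$ is real, does not vanish, and equals $1$ for $t<0$, so $G>0$.

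By \eqref{localT}, the operators $\Psi^*P_2$ and $P_1G^{-1}$ have the same solutions. As in Step 1, they differ by a factor. Therefore, for some smooth $\gamma$,
\[
\Psi^*g_2=e^{2\gamma}g_1,\qquad\Psi^*P_2=e^{-2\gamma}GP_1G^{-1}.
\]
The operator $\Psi^*P_2$ is symmetric with respect to $e^{(n+1)\gamma}d\mathrm{vol}_{g_1}$. So the product of the function $e^{(n-1)\gamma}G^2$ with the symmetric operator $G^{-1}P_1G^{-1}$ is symmetric with respect to $d\mathrm{vol}_{g_1}$. This function is therefore constant, and it equals $1$ for $t<0$. Thus $G=e^{-(n-1)\gamma/2}$, which gives \eqref{equiv}. \qed

\end{document}
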